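\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}\numberwithin{thm}{section}\numberwithin{lem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sd}{\mathsf{d}}
\DeclareMathOperator{\meas}{meas}

\begin{document}
\title{The mixed fourth moment of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the mean value of $\lvert\zeta(1/2+ait)\zeta(1/2+bit)\rvert^{2}$ asymptotically for every pair of distinct positive real numbers $a,b$. When $a/b$ is rational we obtain the full main term with a power saving, and allow a twist by a short Dirichlet polynomial. The method also gives the fourth moment of zeta along vertical arithmetic progressions such as $1/2+in$. These results are unconditional. They rest on the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang for unipotent flows.
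\end{abstract}
\maketitle

\section{Introduction}
Of the moments
$$M_{k}(T)=\int_{0}^{T}\lvert\zeta(1/2+it)\rvert^{2k}dt,\qquad k\in\N,$$
only the first two have been evaluated asymptotically. For $k=2$ the leading term was found by Ingham \cite{Ing}, and Heath-Brown \cite{HB} showed that
\begin{equation}\label{HB}M_{2}(T)=TP_{4}(\log T)+O(T^{7/8+\varepsilon}),\end{equation}
where $P_{4}$ is a quartic polynomial with leading coefficient $1/2\pi^{2}$. Much less is known about the mixed moments
\begin{equation}\label{general}\int_{0}^{T}\zeta(1/2+a_{1}it)\cdots\zeta(1/2+a_{k}it)\,dt,\end{equation}
in which the factors move along the critical line at different speeds. Pliego \cite{Pl1} evaluated a family of these with three factors, and remarked that his arguments do not reach four. In \cite{Pl2} he treated, among other integrals, some with four factors, two of which are partial sums of length at most $T^{1/2}$. Fouvry, Kowalski and Michel \cite[\S2]{FKM} put forward the study of (\ref{general}) as the archimedean counterpart of their toroidal moments of Dirichlet $L$-functions, where products of two and three factors have been considered \cite{FKM,FKMS}.

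We deal here with the mixed analogue of Ingham's integral. For $a,b>0$ and $\xi\in\R$ put
$$M_{a,b}(T;\xi)=\int_{0}^{T}\lvert\zeta(1/2+ait)\rvert^{2}\lvert\zeta(1/2+bit)\rvert^{2}e^{i\xi t}dt,\qquad M_{a,b}(T)=M_{a,b}(T;0).$$
Cauchy's inequality gives $M_{a,b}(T)\ll T(\log T)^{4}$, but we know of no earlier asymptotic formula for any pair $a\neq b$. For a positive rational $r=m/n$ in lowest terms we call $H(r)=mn$ the height of $r$, and we write
$$L(t,r)=\log\frac{t}{2\pi H(r)}+2\gamma,$$
where $\gamma$ is Euler's constant. The letters $q,r,s$ always denote positive rationals.

\begin{thm}\label{thm1}
There is an absolute constant $\delta>0$ with the following property. Let $a,b\in\N$ be distinct and coprime. Then
$$M_{a,b}(T)=TP_{a,b}(\log T)+O\big(T^{1-\delta/(a+b)}\big),$$
where $P_{a,b}$ is the quadratic polynomial defined in (\ref{Pab}), with leading coefficient $\zeta((a+b)/2)^{2}/\zeta(a+b)$. More generally, uniformly for $H(q)\le T^{1/2}$,
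$$M_{a,b}(T;\log q)=\sum_{qr^{a}=s^{b}}\frac{1}{\sqrt{H(r)H(s)}}\int_{0}^{T}L(at,r)L(bt,s)\,dt+O\big(T^{1-\delta/(a+b)}\big).$$
If the $abc$ conjecture holds, both error terms may be replaced by $O(T^{1-\delta})$.
\end{thm}

For example,
$$\int_{0}^{T}\lvert\zeta(1/2+it)\zeta(1/2+2it)\rvert^{2}dt\sim\frac{\zeta(3/2)^{2}}{\zeta(3)}T(\log T)^{2}.$$
On summing over $q$, the second formula evaluates the moment twisted by $\lvert\sum_{n\le T^{\vartheta}}c_{n}n^{-1/2-it}\rvert^{2}$ for arbitrary $c_{n}\ll n^{\varepsilon}$ and $\vartheta<\delta/(a+b)$. For $a=b$ such formulae are due to Hughes and Young \cite{HY} and to Bettin, Bui, Li and Radziwi\l\l{} \cite{BBLR}. Kovaleva \cite{Kov} has treated the case in which the two squares are separated by a large translation instead of a dilation. These works, like \cite{HB}, depend on the binary additive divisor problem. For $a\neq b$ its place is taken by the equation $m_{1}^{a}n_{2}^{b}-n_{1}^{a}m_{2}^{b}=h$.

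The leading term can be found with no diophantine condition on the speeds.

\begin{thm}\label{thm2}
Let $a,b$ be distinct positive real numbers. Then
$$M_{a,b}(T)\sim\sigma_{a,b}T(\log T)^{2},\qquad\text{where}\quad\sigma_{a,b}=\sum_{r^{a}=s^{b}}\frac{1}{\sqrt{H(r)H(s)}}<\infty.$$
One has $\sigma_{a,b}=1$ if $a/b$ is algebraic and irrational. Moreover, there is an absolute $\delta>0$ such that for almost every ratio $a/b$,
$$M_{a,b}(T)=\int_{0}^{T}L(at,1)L(bt,1)\,dt+O(T^{1-\delta}).$$
\end{thm}

Both theorems follow from one statement which is uniform in the twist. Let
$$F_{Y}(t)=\sum_{H(r)\le Y}\frac{L(t,r)}{\sqrt{H(r)}}r^{it}.$$
This is the model for $\lvert\zeta(1/2+it)\rvert^{2}$ suggested by the twisted second moment of Balasubramanian, Conrey and Heath-Brown \cite{BCH}.

\begin{thm}\label{thm3}
There is an absolute constant $\delta>0$ such that for distinct $a,b>0$ and $Y=T^{1/40}$ one has, uniformly for $\xi\in\R$,
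$$M_{a,b}(T;\xi)=\int_{0}^{T}F_{Y}(at)F_{Y}(bt)e^{i\xi t}dt+O(T^{1-\delta}).$$
\end{thm}

The argument continues to apply when $a=b$, provided that $e^{\xi/a}$ is not close to a rational of small height. This has a consequence for discrete moments. Li and Radziwi\l\l{} \cite{LR} compared the twisted second moment of zeta along a vertical arithmetic progression with its continuous counterpart. We make the comparison for the fourth moment.

\begin{thm}\label{thm4}
Let $\alpha>0$ and $\beta\in\R$, and suppose that $e^{2\pi k/\alpha}$ is irrational for every $k\in\N$. Then
$$\sum_{n\le N}\lvert\zeta(1/2+i(\alpha n+\beta))\rvert^{4}\sim\frac{1}{2\pi^{2}}N(\log N)^{4}.$$
If $\alpha$ is algebraic, for instance if $\alpha=1$, then for some $c=c(\alpha)>0$ the sum equals
$$NP_{4}(\log\alpha N)+O\big(N^{1-c/\log\log N}\big).$$
\end{thm}

We now describe the method. The approximate functional equation leads to the inequality
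\begin{equation}\label{ineq}\lvert a\log r-b\log s+\xi\rvert\ll1/T\end{equation}
in rationals of height up to about $T$. Upper bounds for rational points close to a curve go back to Huxley \cite{Hux}. At height $T$, however, we need an asymptotic formula. There each $r$ has about one partner $s$, so the trivial bound and the expected count have the same size. We attach a unimodular lattice to each of the two factors $\lvert\zeta\rvert^{2}$, and write the count as an integral along a curve in $(\SL_{2}(\R)/\SL_{2}(\Z))^{2}$. The integrand has compact support because we work with reduced fractions. Short arcs of the curve are close to unipotent orbits. By the theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW}, these equidistribute at a polynomial rate unless the two lattices are nearly related by a Hecke correspondence of small degree. That can only happen rarely, since the four functions $e^{(\pm1/a\pm1/b)v/2}$ are linearly independent when $a\neq b$. A positivity argument then lets the same estimate control (\ref{ineq}) at all smaller heights.

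Several of these ideas have precedents. The passage from counting to unipotent averages follows work on the quantitative Oppenheim conjecture. When $a=b$ the inequality (\ref{ineq}) concerns a quadratic form of signature $(2,2)$, as in Eskin, Margulis and Mozes \cite{EMM} and in \cite{LMW2}. Our way of avoiding periodic orbits is a simple case of the linearisation technique of Dani and Margulis \cite{DM}, with good functions in the sense of Kleinbock and Margulis \cite{KM}. Equidistribution of expanding curves without a rate was studied by Shah \cite{Sha} and, in products, by Shin \cite{Shi} among others. Pairs of horocycles on the modular surface were treated by Blomer and Michel \cite{BM} and by Burrin \cite{Bur}. Our exponent $\delta$ inherits the unspecified constants of \cite{LMW}, and we do not compute it. Nor do we treat other quadruples in (\ref{general}).

The paper is arranged as follows. Section \ref{prelim} contains preliminary material, and Section \ref{equi} proves the equidistribution statement. The off-diagonal terms of height close to $T$ are estimated in Section \ref{critical}. The others are estimated in Section \ref{smaller}, which ends with the proof of Theorem \ref{thm3}. Theorems \ref{thm1} and \ref{thm2} are deduced in Section \ref{diag}, and Theorem \ref{thm4} in Section \ref{equal}.

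\emph{Notation}: We write $e(x)=e^{2\pi ix}$, and $\|\cdot\|$ is the maximum norm on matrices. Bounds involving $\varepsilon$ or $B$ hold for every fixed $\varepsilon>0$ or $B>0$. Implied constants may depend on $a,b,\alpha,\beta,\varepsilon,B$ and on bounds for smooth weights, but never on $\xi$. The parameter $T$ is large, and a quantity is negligible if it is $O(T^{-B})$.

\section{Preliminary lemmata}\label{prelim}
If $q=m/n\neq1$ then $\lvert\log q\rvert\ge1/\max(m,n)$. On considering separately the case $q\notin[1/2,2]$, we find that
\begin{equation}\label{space}\lvert\log q\rvert\gg H(q)^{-1/2}\qquad(q\neq1).\end{equation}
Since $H(r/s)\le H(r)H(s)$, the logarithms of the $O(G^{1+\varepsilon})$ rationals of height at most $G$ are separated by $\gg1/G$.

For $x>0$ define
$$U(x)=\frac{1}{\pi i}\int_{(1)}\zeta(1+2z)x^{-z}e^{z^{2}}\frac{dz}{z}.$$
Moving the contour shows that for each fixed $j\ge0$,
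\begin{equation}\label{U}x^{j}U^{(j)}(x)\ll\frac{1+\lvert\log x\rvert}{(1+x)^{B}},\qquad U(x)=-\log x+2\gamma+O(x^{B})\quad(x\le1).\end{equation}
We use the standard approximate functional equation, with its terms grouped by reduced fraction.

\begin{lem}\label{afe}
For $t\ge1$ one has $\lvert\zeta(1/2+it)\rvert^{2}=D(t)+O(t^{-2/5})$, where
$$D(t)=\sum_{r}\frac{r^{it}}{\sqrt{H(r)}}U\Big(\frac{2\pi H(r)}{t}\Big).$$
Consequently, for large $t$,
\begin{equation}\label{point}\lvert\zeta(1/2+ait)\zeta(1/2+bit)\rvert^{2}=D(at)D(bt)+O(t^{-1/20}).\end{equation}
\end{lem}
\begin{proof}
The product of the completed zeta function at $1/2+z+it$ and at $1/2+z-it$ is even in $z$. Integrating it against $e^{z^{2}}/z$ along the lines $\mathrm{Re}\,z=\pm3/5$ gives
$$\lvert\zeta(1/2+it)\rvert^{2}=\frac{1}{\pi i}\int_{(3/5)}g_{t}(z)\zeta(1/2+z+it)\zeta(1/2+z-it)e^{z^{2}}\frac{dz}{z}+O(t^{-B}),$$
where $g_{t}(z)$ is the ratio of the gamma factors at $z$ and at $0$. The range $\lvert z\rvert>t^{1/3}$ contributes $O(t^{-B})$. Elsewhere Stirling's formula gives $g_{t}(z)=(t/2\pi)^{z}(1+O(\lvert z\rvert^{2}/t))$. The product of zeta values is the absolutely convergent series $\zeta(1+2z)\sum_{r}H(r)^{-1/2-z}r^{it}$, and the first claim follows. For the second, use the bound $\zeta(1/2+it)\ll t^{1/6+\varepsilon}$ of \cite[Theorem 5.12]{Tit}.
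\end{proof}

The sums $D$ and $F_{Y}$ are unchanged when $r^{it}$ is replaced by $r^{-it}$. We may therefore write the frequencies which occur in our integrals as
$$\lambda=\lambda(r,s)=a\log r-b\log s+\xi.$$
Let $\mathfrak{m}(T)$ be the set of real $\xi$ such that $\lvert\xi-\log q\rvert>T^{-19/20}$ whenever $H(q)\le T^{1/20}$. This set is symmetric about $0$. To handle all four theorems together we shall work under the hypothesis
\begin{equation}\label{hyp}a\neq b,\qquad\text{or}\qquad a=b=1\ \text{ and }\ \xi\in\mathfrak{m}(T).\end{equation}
We fix $\eta=1/400$, and sometimes write $a_{1}=a$ and $a_{2}=b$.

\section{Equidistribution of a curve of pairs of lattices}\label{equi}
Let $\Gamma=\SL_{2}(\Z)$. Let $X=(\SL_{2}(\R)/\Gamma)^{2}$ be the space of pairs of unimodular lattices in $\R^{2}$, with invariant probability measure $m_{X}$. A right-invariant Riemannian metric on $\SL_{2}(\R)^{2}$, fixed as in \cite{LMW}, defines distances and volumes in $X$. Let $\mathcal{H}$ be the diagonal copy of $\SL_{2}(\R)$. The matrices
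$$\su_{\tau}=\begin{pmatrix}1&\tau\\0&1\end{pmatrix},\qquad\sd_{y}=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}$$
act on $X$ through $\mathcal{H}$.

\begin{thm}[Lindenstrauss, Mohammadi and Wang]\label{LMW}
There are absolute constants $\kappa_{0}>0$ and $A,Q_{0}\ge1$, and a Sobolev norm $\|\cdot\|_{\mathrm{Sob}}$, such that for every $x_{0}\in X$ and $S\ge Q\ge Q_{0}$ at least one of the following holds.
\begin{enumerate}
\item[(i)] For every $\varphi\in C_{c}^{\infty}(X)$,
$$\Big\lvert\frac{1}{S}\int_{0}^{S}\varphi(\su_{\tau}x_{0})\,d\tau-\int_{X}\varphi\,dm_{X}\Big\rvert\le Q^{-\kappa_{0}}\|\varphi\|_{\mathrm{Sob}}.$$
\item[(ii)] There are a periodic orbit $\mathcal{H}x$ of volume at most $Q$ and $g\in\SL_{2}(\R)^{2}$ with $\|g\|\le Q$ such that $\mathrm{dist}(\su_{\tau}x_{0},g\mathcal{H}x)\le Q(\tau/S)^{1/A}$ for $0\le\tau\le S$.
\item[(iii)] The injectivity radius at $\sd_{S}^{-1}x_{0}$ is at most $Q/S$.
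\end{enumerate}
\end{thm}
\begin{proof}
This is \cite[Theorem 1.2]{LMW} for the arithmetic lattice $\Gamma\times\Gamma$. In the notation used there we take $T=S$, $R^{A_{1}}=Q$, $r=0$ and $t=\log S$, having first enlarged $A_{1},A_{2}$ so that both are at least $1$.
\end{proof}

All we need about the norm is the following. If $\varphi$ is supported on pairs of lattices with no non-zero vector shorter than $1/R$, where $R\ge1$, then $\|\varphi\|_{\mathrm{Sob}}$ is bounded by a constant times $R^{O(1)}$ times the supremum of the Lie derivatives of $\varphi$ up to an absolutely bounded order.

For $h\in\SL_{2}(\R)$ let $\ell(h)$ be the length of a shortest non-zero vector of $h\Z^{2}$.

\begin{lem}\label{geom}
(a) If $\mathcal{H}x$ is periodic with volume at most $Q$, there is a natural number $d\ll Q$ such that $\sqrt{d}\,\Lambda_{1}\subset\Lambda_{2}$ for every $(\Lambda_{1},\Lambda_{2})\in\mathcal{H}x$.

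(b) Let $h_{1},h_{2}\in\SL_{2}(\R)$ and $\ell=\min(\ell(h_{1}),\ell(h_{2}))$. Every non-zero integer matrix $\sM$ satisfies $\|h_{2}\sM h_{1}^{-1}\|\gg\ell^{2}$. For $R\ge1$ there are $O(R^{4}\ell^{-2})$ integer matrices with $\|h_{2}\sM h_{1}^{-1}\|\le R$. The injectivity radius at $(h_{1}\Z^{2},h_{2}\Z^{2})$ is $\gg\ell^{2}$.
\end{lem}
\begin{proof}
(a) Write $x=(k_{1}\Z^{2},k_{2}\Z^{2})$ and $k=k_{2}^{-1}k_{1}$. The stabiliser of $x$ in $\mathcal{H}$ is conjugate to $\Gamma\cap k\Gamma k^{-1}$, and the volume is proportional to the index of this group in $\Gamma$. Thus $k$ commensurates $\Gamma$, so $\sqrt{d}\,k$ is a primitive integer matrix for some $d\in\N$. The index is then $d\prod_{p\mid d}(1+1/p)\ge d$. The stated inclusion holds at $x$ and is preserved by $\mathcal{H}$.

(b) Put $\ell_{j}=\ell(h_{j})\ll1$. By reduction theory $h_{j}\in k_{j}\,\mathrm{diag}(\ell_{j},\ell_{j}^{-1})\Gamma$ with $k_{j}$ in a fixed compact set, so we may suppose that $h_{j}=\mathrm{diag}(\ell_{j},\ell_{j}^{-1})$. The map $\sM\mapsto h_{2}\sM h_{1}^{-1}$ then multiplies the four entries by $(\ell_{1}\ell_{2})^{\pm1}$ and $(\ell_{1}/\ell_{2})^{\pm1}$, which gives the first two claims. The last follows from the first, applied to $h_{j}(\sM-\Id)h_{j}^{-1}$ with $\sM\in\Gamma$.
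\end{proof}

For the rest of the section we assume (\ref{hyp}), fix a compact interval $I$ of positive length, and take real numbers $w_{1},w_{2}$ with
\begin{equation}\label{w}aw_{1}-bw_{2}+\xi=0,\qquad\lvert w_{1}\rvert,\lvert w_{2}\rvert\le(1-\eta)\log T+O(1).\end{equation}
For $T^{1-\eta/2}\le Z\le T$ and real $v$ we define, with $w=w_{j}+v/a_{j}$,
\begin{equation}\label{h}h_{j}(Z,v)=\sd_{a_{j}Z}\su_{1}\sd_{e^{-w}}=\begin{pmatrix}(a_{j}Z)^{1/2}e^{-w/2}&(a_{j}Z)^{1/2}e^{w/2}\\0&(a_{j}Z)^{-1/2}e^{w/2}\end{pmatrix}.\end{equation}
Put $x(Z,v)=(h_{1}(Z,v)\Z^{2},h_{2}(Z,v)\Z^{2})$ and $\ell(Z,v)=\min_{j}\ell(h_{j}(Z,v))$. Note that $\sd_{y}^{-1}h_{j}(Z,v)=h_{j}(Z/y,v)$.

\begin{lem}\label{cusp}
For $0<\sigma\le1/2$ one has
$$\meas\{v\in I:\ell(Z,v)\le\sigma\}\ll\sigma^{2},\qquad\text{and}\qquad\int_{I}\ell(Z,v)^{-2}dv\ll\log T.$$
\end{lem}
\begin{proof}
Fix $j$, and put $Z'=a_{j}Z$ and $V=e^{w_{j}}$. For $v\in I$ we have $e^{w}\asymp V$ and $Z'\ge e^{\lvert w\rvert}$. Suppose that the image under $h_{j}(Z,v)$ of a non-zero integer vector $(-m,n)$ with $n\ge0$ has length at most $\sigma$. Then
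$$\lvert ne^{w}-m\rvert\le\sigma(e^{w}/Z')^{1/2}\le\tfrac12\min(1,e^{w}),\qquad n\le\sigma(Z'/e^{w})^{1/2}.$$
The first inequality forces $n\ge1$ and $1\le m\le2ne^{w}$. There are thus $O(\sigma(Z/V)^{1/2})$ choices of $n$, and $O(nV)$ choices of $m$ for each. Every pair confines $v$ to a set of measure $O(\sigma(V/Z)^{1/2}/nV)$. This gives the first bound. The second follows by a dyadic dissection, since the entries of (\ref{h}) are $O(T)$ and hence $\ell(Z,v)\gg1/T$.
\end{proof}

The next lemma is where the two speeds are told apart. We use the Tur\'an--Nazarov inequality \cite{Naz} in the following form. If $p(v)=\sum_{k=1}^{n}c_{k}e^{\nu_{k}v}$ with $\nu_{k}\in\R$, and $\mathcal{E}$ is a subset of positive measure of an interval $J$, then for an absolute constant $C$,
\begin{equation}\label{Naz}\sup_{J}\lvert p\rvert\le e^{\meas(J)\max\lvert\nu_{k}\rvert}\Big(\frac{C\meas J}{\meas\mathcal{E}}\Big)^{n-1}\sup_{\mathcal{E}}\lvert p\rvert.\end{equation}

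\begin{lem}\label{avoid}
Let $1\le R\le T^{1/20}$ and $0<\sigma<1$. For an integer matrix $\sM$ with $1\le\det\sM\le R$ put
$$f_{\sM}(v)=\big\|h_{2}(Z,v)\sM h_{1}(Z,v)^{-1}-(\det\sM)^{1/2}\Id\big\|.$$
The set of $v\in I$ for which $f_{\sM}(v)\le\sigma$ for some such $\sM$ has measure $O(R^{2}\sigma^{1/4}\log T)$.
\end{lem}
\begin{proof}
We first show that $\max_{I}f_{\sM}\ge1$. Let $(c_{kl})=\sd_{e^{-w_{2}}}\sM\sd_{e^{w_{1}}}$, so that
\begin{align*}c_{11}&=\sM_{11}e^{(w_{1}-w_{2})/2},&c_{12}&=\sM_{12}e^{-(w_{1}+w_{2})/2},\\c_{21}&=\sM_{21}e^{(w_{1}+w_{2})/2},&c_{22}&=\sM_{22}e^{(w_{2}-w_{1})/2}.\end{align*}
With $\nu_{\pm}=(1/a\pm1/b)/2$, the upper right entry of $h_{2}\sM h_{1}^{-1}$ is
$$\sqrt{ab}\,Z\big(c_{12}e^{-\nu_{+}v}+c_{22}e^{-\nu_{-}v}-c_{11}e^{\nu_{-}v}-c_{21}e^{\nu_{+}v}\big).$$
Suppose that this is bounded by $1$ on $I$. If $a\neq b$, the four exponentials are linearly independent, so every $c_{kl}$ is $O(1/Z)$. This contradicts $\det(c_{kl})\ge1$. If $a=b=1$, we find instead that $c_{12}$, $c_{21}$ and $c_{11}-c_{22}$ are $O(1/Z)$. By (\ref{w}) the integers $\sM_{12},\sM_{21}$ are $O(T^{-\eta/2})$, so they vanish. Then $c_{11}c_{22}\ge1$, whence $c_{11}/c_{22}=1+O(1/Z)$. This says that $\xi=\log(\sM_{11}/\sM_{22})+O(1/Z)$, where $\sM_{11}\sM_{22}\le R$, contrary to $\xi\in\mathfrak{m}(T)$.

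Each component $J$ of $\{v\in I:f_{\sM}(v)<1\}$ therefore has an endpoint at which some entry of the matrix defining $f_{\sM}$ has modulus $1$. That entry is a combination of at most five fixed exponentials. By (\ref{Naz}), the part of $J$ on which $f_{\sM}\le\sigma$ has measure $O(\sigma^{1/4}\meas J)$. Summing over $J$ and $\sM$, and using Lemma \ref{geom}(b), we see that the measure in question is
$$\ll\sigma^{1/4}\int_{I}\#\{\sM:f_{\sM}(v)<1\}\,dv\ll\sigma^{1/4}R^{2}\int_{I}\ell(Z,v)^{-2}dv.$$
Lemma \ref{cusp} completes the proof.
\end{proof}

\begin{prop}\label{propequi}
Let $Q=T^{\eta/(80A)}$ and $S=Q^{40A}=T^{\eta/2}$. For all $v\in I$ outside a set of measure $O(Q^{-1}\log T)$, alternative (i) of Theorem \ref{LMW} holds with $x_{0}=x(T,v)$.
\end{prop}
\begin{proof}
By Lemma \ref{cusp} we may assume that $\ell(T,v)\ge1/Q$ and $\ell(T/S,v)\ge1/Q$. The injectivity radius at $\sd_{S}^{-1}x_{0}=x(T/S,v)$ is then $\gg Q^{-2}$, so (iii) fails.

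Suppose that (ii) holds with $g=(g_{1},g_{2})$. Let $d\ll Q$ be as in Lemma \ref{geom}(a), and write $h_{j}=h_{j}(T,v)$. For each $\tau\in[0,1]$ there are $e_{1},e_{2}\in\SL_{2}(\R)$, of the form $\Id+O(Q^{-39})$, such that the lattices $g_{j}^{-1}e_{j}\su_{\tau}h_{j}\Z^{2}$ form a point of $\mathcal{H}x$. Hence there is an integer matrix $\sM_{\tau}$ of determinant $d$ with
\begin{equation}\label{Theta}\su_{\tau}h_{2}\sM_{\tau}h_{1}^{-1}\su_{-\tau}=\sqrt{d}\,e_{2}^{-1}g_{2}g_{1}^{-1}e_{1}=\Theta+O(Q^{-36}).\end{equation}
Here $\Theta=\sqrt{d}\,g_{2}g_{1}^{-1}$ is independent of $\tau$, and $\|\Theta\|\ll Q^{3}$.

Take $\tau=Q^{-6}$. Comparing (\ref{Theta}) at $\tau$ and at $0$ gives $\|h_{2}(\sM_{\tau}-\sM_{0})h_{1}^{-1}\|\ll Q^{-3}$, so $\sM_{\tau}=\sM_{0}$ by Lemma \ref{geom}(b). The matrix $\Xi=h_{2}\sM_{0}h_{1}^{-1}$ therefore satisfies $\|\Xi\|\ll Q^{3}$ and $\|\su_{\tau}\Xi\su_{-\tau}-\Xi\|\ll Q^{-36}$. The top row of this difference is $(\tau\Xi_{21},\ \tau(\Xi_{22}-\Xi_{11})-\tau^{2}\Xi_{21})$, so $\Xi_{21}$ and $\Xi_{22}-\Xi_{11}$ are $O(Q^{-30})$. Since $\det\Xi=d$, after changing the sign of $\sM_{0}$ if necessary both diagonal entries are $\sqrt{d}+O(Q^{-27})$. With $y=Q^{16}$ it follows that
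$$h_{2}(T/y,v)\sM_{0}h_{1}(T/y,v)^{-1}=\sd_{y}^{-1}\Xi\sd_{y}=\begin{pmatrix}\Xi_{11}&\Xi_{12}/y\\y\Xi_{21}&\Xi_{22}\end{pmatrix}=\sqrt{d}\,\Id+O(Q^{-13}).$$
By Lemma \ref{avoid} with $Z=T/y$, $R\asymp Q$ and $\sigma=Q^{-12}$, such $v$ lie in a set of measure $O(Q^{-1}\log T)$.
\end{proof}

\section{Off-diagonal contribution at the critical height}\label{critical}
Call a smooth function on $(0,\infty)^{k}$ \emph{admissible} if it is supported in a fixed compact set and each of its partial derivatives is $O(1)$. It may otherwise depend on all our parameters, and we extend it by zero to $\R^{k}$. For an admissible $W$ on $(0,\infty)^{5}$ put
$$K(\mathbf{x};z)=\int W(\mathbf{x},y)e^{iyz}dy\qquad(\mathbf{x}\in\R^{4}).$$
Every derivative of $K$ is $O((1+\lvert z\rvert)^{-B})$. For $M_{1},N_{1},M_{2},N_{2}\ge1$ we consider
$$\mathcal{S}=\sum_{(m_{1},n_{1})=(m_{2},n_{2})=1}K\Big(\frac{m_{1}}{M_{1}},\frac{n_{1}}{N_{1}},\frac{m_{2}}{M_{2}},\frac{n_{2}}{N_{2}};T\lambda\Big),\qquad\lambda=\lambda\Big(\frac{m_{1}}{n_{1}},\frac{m_{2}}{n_{2}}\Big).$$

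\begin{prop}\label{key}
There is an absolute constant $\kappa\in(0,\eta]$ such that, if (\ref{hyp}) holds and
$$T^{1-\kappa}\le M_{j}N_{j}\le T^{1+\kappa}\qquad(j=1,2),$$
then $\mathcal{S}\ll T^{1-\kappa}$.
\end{prop}

The proposition is the union of the next two lemmata. In both we keep its hypotheses and write $E=T^{\eta}$.

\begin{lem}\label{interior}
If $\kappa$ is a sufficiently small absolute constant and $M_{1},N_{1},M_{2},N_{2}\ge E$, then $\mathcal{S}\ll T^{1-\kappa}$.
\end{lem}
\begin{proof}
Put $P=T^{\kappa}$. In this proof $C$ denotes an absolute constant, independent of $\kappa$, which may grow from line to line. Fix a smooth $\psi$ supported in $[-1,1]$, equal to $1$ near $0$, with $\int\psi=1$. Inserting the factor $\psi(T\lambda/P)$ changes $\mathcal{S}$ by a negligible amount. Let $w_{1}=\log(M_{1}/N_{1})$ and $w_{2}=(aw_{1}+\xi)/b$. Unless the new sum is empty, $w_{2}=\log(M_{2}/N_{2})+O(1)$. As $(M_{j}/N_{j})^{\pm1}\le TP/E^{2}\le T/E$, condition (\ref{w}) holds.

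For positive real $m_{j},n_{j}$ put $v_{j}=a_{j}(\log(m_{j}/n_{j})-w_{j})$, so that $\lambda=v_{1}-v_{2}$. Define $f$ on $\R\times\R^{2}\times\R^{2}$ by
$$f(v,p_{1},p_{2})=\psi(T(v-v_{1}))\,\psi\Big(\frac{T\lambda}{P}\Big)K\Big(\frac{m_{1}}{M_{1}},\frac{n_{1}}{N_{1}},\frac{m_{2}}{M_{2}},\frac{n_{2}}{N_{2}};T\lambda\Big),\quad p_{j}=h_{j}(T,v)\binom{-m_{j}}{n_{j}},$$
and by $f=0$ when the $m_{j},n_{j}$ are not all positive. Write $p_{j}=(z_{j}y_{j},y_{j})$ and $w=w_{j}+v/a_{j}$. Then (\ref{h}) gives
$$n_{j}=(a_{j}T)^{1/2}e^{-w/2}y_{j},\qquad m_{j}=(a_{j}T)^{1/2}e^{w/2}y_{j}\Big(1-\frac{z_{j}}{a_{j}T}\Big),$$
$$T(v-v_{j})=-a_{j}T\log\Big(1-\frac{z_{j}}{a_{j}T}\Big).$$
On the support of $f$ we thus have $v\ll1$, $z_{j}\ll P$ and $y_{j}\asymp(M_{j}N_{j}/T)^{1/2}$. In particular $P^{-2}\le\lvert p_{j}\rvert\le P^{2}$. The same formulae show that the derivatives of $f$ of order $k$ in $(v,p_{1},p_{2})$ are $O(P^{Ck})$. Now set
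$$\Phi(v,(\Lambda_{1},\Lambda_{2}))=\sum_{p_{1},p_{2}}f(v,p_{1},p_{2}),$$
where $p_{j}$ runs over the primitive vectors of $\Lambda_{j}$. A unimodular lattice with a primitive vector $p$ has no non-zero vector shorter than $\min(\lvert p\rvert,1/\lvert p\rvert)$. So $\Phi(v,\cdot)$ is supported on pairs of lattices with no non-zero vector shorter than $P^{-2}$, and the sum has $O(P^{C})$ terms. It follows that $\Phi(v,\cdot)\in C_{c}^{\infty}(X)$, and that $\Phi$, its first derivatives and $\|\Phi(v,\cdot)\|_{\mathrm{Sob}}$ are all $O(P^{C})$.

By construction,
\begin{equation}\label{SPhi}\mathcal{S}=T\int\Phi(v,x(T,v))\,dv+O(1).\end{equation}
Siegel's mean value formula \cite{Sie} states that the average over unimodular lattices of the sum of a function over primitive vectors is $\zeta(2)^{-1}$ times its integral. Applying it in each factor gives
$$T\iint\Phi\,dm_{X}dv=\frac{1}{\zeta(2)^{2}}\int\psi\Big(\frac{T\lambda}{P}\Big)K\Big(\frac{m_{1}}{M_{1}},\frac{n_{1}}{N_{1}},\frac{m_{2}}{M_{2}},\frac{n_{2}}{N_{2}};T\lambda\Big)dm_{1}dn_{1}dm_{2}dn_{2}.$$
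This is negligible. To see this, remove $\psi$, insert the definition of $K$, and integrate by parts against $m_{1}^{iaTy}$, noting that $y\asymp1$.

Let $Q,S$ be as in Proposition \ref{propequi}. For $0\le\tau\le S$ and $\sigma=\tau/(2a_{j}T)$ we have
$$h_{j}(T,v+\tau/T)h_{j}(T,v)^{-1}=\begin{pmatrix}e^{-\sigma}&2a_{j}T\sinh\sigma\\0&e^{\sigma}\end{pmatrix}=\big(\Id+O(S^{2}/T)\big)\su_{\tau}.$$
Replace $v$ by $v+\tau/T$ in (\ref{SPhi}) and average over $\tau$. For a suitable fixed interval $I$ this gives
$$\mathcal{S}=T\int_{I}\frac{1}{S}\int_{0}^{S}\Phi(v,\su_{\tau}x(T,v))\,d\tau\,dv+O(P^{C}S^{2}).$$
Proposition \ref{propequi}, with $\varphi=\Phi(v,\cdot)$, now yields
$$\mathcal{S}\ll P^{C}\big(TQ^{-\kappa_{0}}+TQ^{-1}\log T+S^{2}\big).$$
This is $O(T^{1-\kappa})$ once $\kappa$ is small in terms of $\eta,\kappa_{0},A$ and $C$.
\end{proof}

When one of the variables is very short, (\ref{w}) may fail. The corresponding fractions then have small numerator or denominator, and classical estimates suffice.

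\begin{lem}\label{boundary}
If $\kappa\le\eta$ and $\min(M_{1},N_{1},M_{2},N_{2})<E$, then $\mathcal{S}\ll T/E$.
\end{lem}
\begin{proof}
Inverting both fractions, or interchanging $(a,m_{1},n_{1})$ with $(b,m_{2},n_{2})$, changes the sign of $\lambda$ provided that we also change the sign of $\xi$. After complex conjugation we obtain a sum of the same shape, and (\ref{hyp}) is preserved. We may therefore assume that $N_{1}<E$, so that $TE^{-2}\le M_{1}\le TE$.

Fix $n_{1},m_{2},n_{2}$, and put $\mathbf{y}=(n_{1}/N_{1},m_{2}/M_{2},n_{2}/N_{2})$ and $x=n_{1}(m_{2}/n_{2})^{b/a}e^{-\xi/a}$. Then $\lambda=a\log(m_{1}/x)$, and the sum over $m_{1}$ is negligible unless $x\asymp M_{1}$. In that case, with $z=T(m_{1}-x)/x$, the summand is
$$K(x/M_{1},\mathbf{y};az)+O\big(T^{-1}(1+\lvert z\rvert)^{-2}\big)$$
for every integer $m_{1}$. This follows from the mean value theorem when $\lvert z\rvert\le T^{1/2}$, and from the decay of $K$ otherwise. We remove the condition $(m_{1},n_{1})=1$ by M\"obius inversion. For each $d\mid n_{1}$, Poisson summation gives
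$$\sum_{d\mid m_{1}}K(x/M_{1},\mathbf{y};az)=\sum_{k\ge1}\frac{1}{k}W_{1}\Big(\frac{x}{M_{1}},\mathbf{y},\frac{2\pi kx}{aTd}\Big)e(-kx/d),$$
where $W_{1}(\mathbf{x},y)=yW(\mathbf{x},y)$. Only $k\asymp Td/M_{1}$ occur, and there are $O(E^{2})$ pairs $(n_{1},d)$. Hence $\mathcal{S}\ll E^{4}+E^{2}\max\lvert\Sigma\rvert$, the maximum being taken over sums
$$\Sigma=\sum_{(m,n)=1}\Omega\Big(\frac{m}{M_{2}},\frac{n}{N_{2}}\Big)e\big(-\theta(m/n)^{b/a}\big),\qquad\theta=le^{-\xi/a}.$$
Here $\Omega$ is admissible, $\theta(M_{2}/N_{2})^{b/a}\asymp T$, and $l=kn_{1}/d$ is a natural number with $l\ll E^{3}$. It suffices to show that $\Sigma\ll TE^{-3}$. In each case below we fix one variable, remove the coprimality condition by summing over its divisors, and then sum over the other variable.

Suppose first that $N_{2}\ge T^{2/5}$. We sum over $n$, whose exponent in the phase is negative. The third derivative test \cite[Theorem 5.11]{Tit} and partial summation give
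$$\Sigma\ll T^{\varepsilon}M_{2}\big(N_{2}^{1/2}T^{1/6}+N_{2}T^{-1/6}\big)\ll ET^{29/30+\varepsilon}\ll TE^{-3}.$$

Suppose next that $N_{2}<T^{2/5}$ and $a\neq b$. We sum over $m$, whose exponent is not $1$. The second derivative test \cite[Theorem 5.9]{Tit} gives
$$\Sigma\ll T^{\varepsilon}N_{2}\big(T^{1/2}+M_{2}T^{-1/2}\big)\ll T^{9/10+\varepsilon}\ll TE^{-3}.$$

Finally let $N_{2}<T^{2/5}$ and $a=b=1$, and note that $N_{2}/M_{2}\le ET^{-1/5}$. Write $m=um'$ and $n=un'$, where $u$ is the variable of M\"obius inversion. The sum over $m'$ is $O(M_{2}/u)$. By Poisson summation it is negligible unless $\theta/n'$ lies within $uE/M_{2}$ of an integer. In that event $n'$ divides an integer $J$ with $J-\theta\ll EN_{2}/M_{2}$. Thus $J$ is the integer nearest to $\theta$, and $J=\theta(1+O(E/T))$ is positive. If such a $J$ exists then
$$\xi=\log(l/J)+O(E/T),\qquad H(l/J)\ll E^{3}TN_{2}/M_{2}\le E^{4}N_{2}^{2}.$$
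Since $\xi\in\mathfrak{m}(T)$ and $T^{1/20}=E^{20}$, this forces $N_{2}\gg E^{8}$. The divisor bound now gives
$$\Sigma\ll1+\sum_{n'\mid J}\sum_{u\ll N_{2}}M_{2}/u\ll T^{1+\varepsilon}E/N_{2}\ll TE^{-3}.$$
If there is no such $J$ then $\Sigma$ is negligible.
\end{proof}

\section{Off-diagonal contribution at smaller heights}\label{smaller}
Fix $\kappa$ as in Proposition \ref{key} and put $\rho=\kappa/3$. Let $\mathcal{N}(G_{1},G_{2},\Delta)$ be the number of pairs $(r,s)$ with $H(r)\le G_{1}$, $H(s)\le G_{2}$ and $\lvert\lambda\rvert\le\Delta$. Write $G=\max(G_{1},G_{2})$ and $G_{0}=\min(G_{1},G_{2})$, where $G_{1},G_{2}\ge1$. The spacing property following (\ref{space}) gives
\begin{equation}\label{triv}\mathcal{N}(G_{1},G_{2},\Delta)\ll G_{0}^{1+\varepsilon}(1+G\Delta).\end{equation}
We improve on this when $G_{1}=G_{2}$ by applying Proposition \ref{key} at a scale slightly larger than $G$.

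\begin{lem}\label{count}
Suppose that $a\neq b$, or that $a=b=1$, $\xi\in\mathfrak{m}(T)$, $G\le T^{2}$ and $\Delta\le T^{-19/20}$. Then
$$\mathcal{N}(G,G,\Delta)\ll G^{1+\varepsilon}(G\Delta+G^{-\rho}).$$
\end{lem}
\begin{proof}
Let $a\neq b$, and put $Z=G^{1+\rho}$. We may take $G$ large. As $\xi$ is arbitrary, a covering argument reduces us to proving the bound $O(G^{1-\rho+\varepsilon})$ when $\Delta=1/Z$. Write $r=m_{1}/n_{1}$ and $s=m_{2}/n_{2}$ in lowest terms, and split into dyadic boxes $M_{j}\le m_{j}<2M_{j}$, $N_{j}\le n_{j}<2N_{j}$. By (\ref{triv}) we need only consider boxes with $G^{1-\rho}\le M_{j}N_{j}\le G$ for both $j$.

Choose a smooth $\omega_{0}\ge0$ which is supported in $[1/2,3]$ and equals $1$ on $[1,2]$. Choose also a smooth even real function $\phi$, supported in $[-1,1]$, such that $\int\phi(y)e^{iyz}dy$ is non-negative for all real $z$ and at least $1$ for $\lvert z\rvert\le1$. The number of solutions in the box is at most
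$$\frac{1}{Z}\int\phi\Big(\frac{t}{Z}\Big)D_{1}(at)D_{2}(-bt)e^{i\xi t}dt,\qquad D_{j}(t)=\sum_{(m,n)=1}\omega_{0}\Big(\frac{m}{M_{j}}\Big)\omega_{0}\Big(\frac{n}{N_{j}}\Big)\Big(\frac{m}{n}\Big)^{it}.$$
A smooth partition of unity splits the integral into a piece with $\lvert t\rvert\ll G$ and $O(\log G)$ pieces with $\pm t\asymp T'$, where $G\le T'\ll Z$. Each $D_{j}$ has $O(G)$ terms, with frequencies separated by $\gg1/G$. By Cauchy's inequality and the mean value theorem of Montgomery and Vaughan \cite{MV}, the first piece is $O(G^{2}/Z)=O(G^{1-\rho})$. Each other piece is $T'/Z$ times a sum $\mathcal{S}$ formed with $T'$ in place of $T$, or the conjugate of one. Since $(T')^{1-\kappa}\le M_{j}N_{j}\le T'$, Proposition \ref{key} bounds it by $O(Z^{1-\kappa})=O(G^{1-\rho})$.

Now let $a=b=1$, and put $q=s/r$, so that $\lambda=\xi-\log q$. Every solution has $T^{1/20}<H(q)\le G^{2}$. There are $O(1+R\Delta)$ possible $q$ with $H(q)\asymp R$. For each of them the pair $(m_{2}n_{1},m_{1}n_{2})$ takes $O(GR^{-1/2})$ values, and each value arises from $O(G^{\varepsilon})$ pairs $(r,s)$. Summing over dyadic $R$ gives $O(G^{1+\varepsilon}(T^{-1/40}+G\Delta))$, which suffices.
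\end{proof}

Using (\ref{triv}), and also its geometric mean with the lemma, we obtain under the same hypotheses
\begin{equation}\label{both}\frac{\mathcal{N}(G_{1},G_{2},\Delta)}{\sqrt{G_{1}G_{2}}}\ll G^{\varepsilon}(1+G\Delta)\min\big(G_{0}/G,\ G\Delta+G^{-\rho}\big)^{1/2}.\end{equation}
Write $H(r,s)=\max(H(r),H(s))$. When $a\neq b$, a dyadic summation of (\ref{both}) gives, for $R\ge1$ and uniformly in $\xi$,
\begin{equation}\label{tail}\sum_{\substack{H(r,s)\ge R\\\lvert\lambda\rvert\le H(r,s)^{-2}}}\frac{1}{\sqrt{H(r)H(s)}}\ll R^{-\rho/3}.\end{equation}

\begin{prop}\label{smooth}
Fix $\phi\in C_{c}^{\infty}(0,\infty)$, let $T^{1/40}\le Y\le T^{1/20}$, and put
$$\mathcal{E}(t)=\lvert\zeta(1/2+ait)\zeta(1/2+bit)\rvert^{2}-F_{Y}(at)F_{Y}(bt).$$
If (\ref{hyp}) holds, then
$$\int\phi(t/T)\mathcal{E}(t)e^{i\xi t}dt\ll T^{1-\rho/100}.$$
\end{prop}
\begin{proof}
By (\ref{point}), the first term of $\mathcal{E}$ contributes $\sum_{r,s}(H(r)H(s))^{-1/2}J(r,s)+O(T^{19/20})$, where
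$$J(r,s)=\int\phi\Big(\frac{t}{T}\Big)U\Big(\frac{2\pi H(r)}{at}\Big)U\Big(\frac{2\pi H(s)}{bt}\Big)e^{i\lambda t}dt\ll\frac{T(\log T)^{2}}{(1+T\lvert\lambda\rvert)^{B}(1+H(r,s)/T)^{B}}.$$
The bound comes from (\ref{U}) and integration by parts. By the second formula in (\ref{U}), the pairs with $H(r,s)\le Y$ cancel the contribution of $F_{Y}(at)F_{Y}(bt)$ up to a negligible error.

Write $r=m_{1}/n_{1}$ and $s=m_{2}/n_{2}$ in lowest terms. Take a smooth $\omega\ge0$ supported in $[1/2,2]$ with $\sum_{k\ge0}\omega(m/2^{k})=1$ for $m\ge1$, and use it to split all four variables into dyadic boxes. Call a box critical if $T^{1-\kappa/2}\le M_{j}N_{j}\le T^{1+\kappa}$ for $j=1,2$. A critical box contains no pair with $H(r,s)\le Y$. Its contribution is $T(\log T)^{2}(M_{1}N_{1}M_{2}N_{2})^{-1/2}\mathcal{S}$, where $\mathcal{S}$ is formed with the admissible weight
$$W(\mathbf{x},y)=\frac{\phi(y)}{(\log T)^{2}}U\Big(\frac{2\pi M_{1}N_{1}x_{1}x_{2}}{aTy}\Big)U\Big(\frac{2\pi M_{2}N_{2}x_{3}x_{4}}{bTy}\Big)\prod_{k=1}^{4}\frac{\omega(x_{k})}{\sqrt{x_{k}}}.$$
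By Proposition \ref{key}, the critical boxes contribute $O(T^{1-\kappa/2+\varepsilon})$ in all.

We estimate what remains in absolute value. We may discard the pairs with $H(r,s)>T^{1+\varepsilon}$ or $\lvert\lambda\rvert>\Delta=T^{\varepsilon-1}$. The others fall into $O((\log T)^{2})$ ranges $H(r)\asymp G_{1}$, $H(s)\asymp G_{2}$, with
$$Y\ll G\ll T^{1+\varepsilon},\qquad G_{0}\ll T^{1-\kappa/2}.$$
Apply the first bound in (\ref{both}) if $G\ge T^{1-\kappa/4}$, and the second otherwise. Each range then contributes $O(T^{1+\varepsilon}(T^{-\kappa/8}+Y^{-\rho/2}))$, which is acceptable.
\end{proof}

\emph{Proof of Theorem \ref{thm3}.} Let $Y=T^{1/40}$ and $T^{1/2}\le T'\le T$. Let $V$ be the piecewise linear function which equals $1$ on $[T',2T']$ and vanishes outside $[T'-1,2T'+1]$. Fix $\phi\in C_{c}^{\infty}(0,\infty)$ equal to $1$ on $[1/2,4]$. Fourier inversion gives
\begin{equation}\label{four}V(t)=\phi(t/T')\int\widehat{V}(\nu)e^{i\nu t}d\nu,\end{equation}
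with $\widehat{V}(\nu)\ll\min(T',\lvert\nu\rvert^{-1},\nu^{-2})$, so that $\int\lvert\widehat{V}\rvert\ll\log T$. As $a\neq b$, Proposition \ref{smooth} applies at the scale $T'$ with every twist $\xi+\nu$. Since also $\mathcal{E}(t)\ll T^{2/3+\varepsilon}$ on the support of $V$, we obtain
$$\int_{T'}^{2T'}\mathcal{E}(t)e^{i\xi t}dt\ll T^{1-\rho/100}\log T.$$
We sum this over $T'=T/2,T/4,\ldots$. The remaining range $t\le2T^{1/2}$ contributes $O(T^{3/5})$, by (\ref{HB}) and a trivial bound for $F_{Y}$. The theorem follows with any $\delta<\rho/100$.\qed

\section{Analysis of the diagonal contribution}\label{diag}
Let $a\neq b$ and $Y=T^{1/40}$, and fix $0<\delta<\rho/120$. For $H(r,s)\le Y$, integration by parts on $[1,T]$ gives
$$I(r,s):=\int_{0}^{T}L(at,r)L(bt,s)e^{i\lambda t}dt\ll(\log T)^{2}\min(T,1+\lvert\lambda\rvert^{-1}).$$
The pairs with $\lvert\lambda\rvert>T^{-2/3}$ therefore contribute $O(YT^{2/3+\varepsilon})$ to the main term of Theorem \ref{thm3}. Hence
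\begin{equation}\label{near}M_{a,b}(T;\xi)=\sum_{\substack{H(r,s)\le Y\\\lvert\lambda\rvert\le T^{-2/3}}}\frac{I(r,s)}{\sqrt{H(r)H(s)}}+O(T^{1-\delta}).\end{equation}
Every pair in this sum satisfies $\lvert\lambda\rvert\le H(r,s)^{-2}$, so (\ref{tail}) applies to it.

\medskip
\emph{Proof of Theorem \ref{thm1}.} Take $\xi=\log q$, so that $\lambda$ is the logarithm of the rational $qr^{a}s^{-b}$. By (\ref{tail}), applied dyadically, the terms of (\ref{near}) with $\lambda=0$ may be extended to all heights at a cost of $O(T^{1+\varepsilon}Y^{-\rho/3})$. This gives the stated main term. If $0<\lvert\lambda\rvert\le T^{-2/3}$, then (\ref{space}) shows that $H(q)H(r)^{a}H(s)^{b}\gg T^{4/3}$, whence $H(r,s)\ge T^{1/(2a+2b)}$. By (\ref{tail}) these terms contribute $O(T^{1-\rho/(6a+6b)+\varepsilon})$, and the second formula of the theorem follows.

Under the $abc$ conjecture there are no such terms. Indeed, write $qr^{a}s^{-b}=m/n\neq1$ in lowest terms. The radical of $mn$ is at most $H(q)H(r)H(s)\le T^{11/20}$, and $mn\le T^{a+b}$. The conjecture then gives $\lvert\lambda\rvert\ge\lvert m-n\rvert/\max(m,n)\gg T^{-11/20-\varepsilon}$.

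It remains to compute the main term for $q=1$. As $(a,b)=1$, the solutions of $r^{a}=s^{b}$ are $(r,s)=(u^{b},u^{a})$ with $u$ a positive rational. Put
$$\mathcal{G}(z)=\sum_{u}H(u)^{-z}=\frac{\zeta(z)^{2}}{\zeta(2z)},\qquad z_{0}=\frac{a+b}{2},\qquad c_{a}=\log\frac{a}{2\pi}+2\gamma,$$
and define $c_{b}$ likewise. Then $\sum_{u}H(u)^{-z_{0}}L(at,u^{b})L(bt,u^{a})=R_{a,b}(\log t)$, where
$$R_{a,b}(x)=\mathcal{G}(z_{0})(x+c_{a})(x+c_{b})+\mathcal{G}'(z_{0})\big(a(x+c_{a})+b(x+c_{b})\big)+ab\,\mathcal{G}''(z_{0}).$$
Integrating over $[0,T]$ gives $TP_{a,b}(\log T)$, with
\begin{equation}\label{Pab}P_{a,b}=R_{a,b}-R_{a,b}'+R_{a,b}''.\end{equation}
This completes the proof.\qed

\medskip
\emph{Proof of Theorem \ref{thm2}.} Take $\xi=0$. The series $\sigma_{a,b}$ converges by (\ref{tail}). Fix $R$. For large $T$, the pairs in (\ref{near}) with $H(r,s)<R$ are exactly those with $\lambda=0$, and each has $I(r,s)\sim T(\log T)^{2}$. By (\ref{tail}),
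$$M_{a,b}(T)=\big(\sigma_{a,b}+o(1)+O(R^{-\rho/3})\big)T(\log T)^{2},$$
and we let $R\to\infty$. If $a/b$ is algebraic and irrational, the Gelfond--Schneider theorem shows that $r^{a}=s^{b}$ only when $r=s=1$.

Finally let $s\neq1$. By (\ref{space}), the set of real $y$ with $\lvert\log r-y\log s\rvert\le(H(r)H(s))^{-2}$ has measure $O(H(r)^{-2}H(s)^{-3/2})$, which is summable over $r$ and $s$. We apply the Borel--Cantelli lemma, and use (\ref{space}) directly when $s=1$. For almost every $y=b/a$ this gives $\lvert\lambda\rvert\gg(H(r)H(s))^{-2}$ for all $(r,s)\neq(1,1)$. For large $T$ only the pair $(1,1)$ is then left in (\ref{near}).\qed

\section{The instance $a=b=1$}\label{equal}
Take $a=b=1$ and $Y=T^{1/40}$ in Proposition \ref{smooth}. If $\xi\in\mathfrak{m}(T)$ and $H(r,s)\le Y$, then $\lvert\lambda\rvert>T^{-19/20}$, so the contribution of $F_{Y}(t)^{2}$ is negligible. Thus for fixed $\phi\in C_{c}^{\infty}(0,\infty)$,
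\begin{equation}\label{minor}\int\phi(t/T)\lvert\zeta(1/2+it)\rvert^{4}e^{i\xi t}dt\ll T^{1-\rho/100}\qquad(\xi\in\mathfrak{m}(T)).\end{equation}
The complementary frequencies are covered by the twisted fourth moment.

\begin{lem}\label{major}
Let $V\ge0$ be smooth and supported in $[T/2,4T]$, with $V^{(j)}\ll T^{-19j/20}$ for each $j\ge0$. If $H(q)\le T^{1/20}$ and $\lvert\xi-\log q\rvert\le2T^{-19/20}$, then
$$\int V(t)\lvert\zeta(1/2+it)\rvert^{4}e^{i\xi t}dt\ll H(q)^{-1/3}T(\log T)^{4}.$$
\end{lem}
\begin{proof}
Put $\nu=\xi-\log q$. The function $V(t)e^{i\nu t}$ is a linear combination of $V(t)$, $V(t)(2+\cos\nu t)$ and $V(t)(2+\sin\nu t)$, each of which satisfies the hypotheses on $V$. So we may assume that $\xi=\log q$.

Introduce shifts $z_{1},\ldots,z_{4}$ into the four zeta factors, with $\lvert z_{j}\rvert=3^{j}/\log T$. Hughes and Young \cite[Theorem 1.1]{HY} express the shifted integral as a sum of six main terms, with error
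$$O\big(T^{3/4+\varepsilon}H(q)^{7/8}(T^{1/20})^{9/4}\big)=O(T^{29/32+\varepsilon}).$$
Each main term has the form $H(q)^{-1/2}\mathcal{A}\mathcal{B}\int V(t)(t/2\pi)^{z}dt$ with $z\ll1/\log T$. Here $\mathcal{A}$ is a product of four values $\zeta(1\pm z_{j}\pm z_{k})$ with $j\neq k$, divided by a value $\zeta(2+O(1/\log T))$. Hence $\mathcal{A}\ll(\log T)^{4}$. The factor $\mathcal{B}$ is a product, over the prime powers $p^{l}$ exactly dividing $H(q)$, of quotients of two series. The numerator is majorised by $\sum_{j\ge0}(j+1)(j+l+1)p^{-j+O((j+l)/\log T)}\ll l+1$. The denominator is the Euler factor of $\mathcal{A}$ at $p$, which has modulus $\asymp1$. Hence $\mathcal{B}\ll H(q)^{\varepsilon}$. The shifted integral therefore satisfies the stated bound. It is holomorphic in the shifts, so Cauchy's formula gives the same bound at the origin.
\end{proof}

\emph{Proof of Theorem \ref{thm4}.} Put $T_{0}=T^{24/25}$. Let $V\ge0$ be a smooth majorant or minorant of the indicator function of $(T,2T]$, which agrees with it at distance more than $T_{0}$ from the endpoints and satisfies $V^{(j)}\ll T_{0}^{-j}$. Write
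$$\mathcal{I}(\xi)=\int V(t)\lvert\zeta(1/2+it)\rvert^{4}e^{i\xi t}dt,\qquad\xi_{k}=2\pi k/\alpha,\qquad t_{n}=\alpha n+\beta.$$
As in \cite{LR}, we pass from the sum to these integrals by Poisson summation. By (\ref{point}) and (\ref{U}) we may first replace $\lvert\zeta(1/2+it)\rvert^{4}$ by $D(t)^{2}$, with $D$ truncated to heights at most $T^{2}$. Its frequencies then have modulus at most $4\log T$. Integration by parts shows that the terms with $\lvert k\rvert>\alpha\log T$ have a negligible sum. Restoring zeta in the other terms gives
\begin{equation}\label{pois}\sum_{n}V(t_{n})\lvert\zeta(1/2+it_{n})\rvert^{4}=\frac{1}{\alpha}\sum_{\lvert k\rvert\le\alpha\log T}e(-k\beta/\alpha)\mathcal{I}(\xi_{k})+O(T^{19/20+\varepsilon}).\end{equation}
By (\ref{HB}) we have $\mathcal{I}(0)=M_{2}(2T)-M_{2}(T)+O(T_{0}T^{\varepsilon})$.

Call $k\neq0$ exceptional if $\lvert\xi_{k}-\log q_{k}\rvert\le2T^{-19/20}$ for some $q_{k}$ of height at most $T^{1/20}$. If $k\neq0$ is not exceptional, then $\xi_{k}+\nu\in\mathfrak{m}(T)$ whenever $\lvert\nu\rvert\le T^{-19/20}$. Expand $V$ as in (\ref{four}), with $T'=T$. We now have $\widehat{V}(\nu)\ll\min(T,\lvert\nu\rvert^{-1}(1+T_{0}\lvert\nu\rvert)^{-B})$, so the larger $\nu$ are negligible, and (\ref{minor}) gives $\mathcal{I}(\xi_{k})\ll T^{1-\rho/100}\log T$. To the exceptional $k$ we apply Lemma \ref{major}. Using both the majorant and the minorant in (\ref{pois}), we conclude that
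\begin{equation}\label{dyad}\sum_{T<t_{n}\le2T}\lvert\zeta(1/2+it_{n})\rvert^{4}=\frac{M_{2}(2T)-M_{2}(T)}{\alpha}+O\big(T^{1-\rho/200}+\Upsilon T(\log T)^{4}\big),\end{equation}
where $\Upsilon$ is the sum of $H(q_{k})^{-1/3}$ over the exceptional $k$ with $\lvert k\rvert\le\alpha\log T$.

For these $k$ one has $H(q_{k})\gg e^{2\pi\lvert k\rvert/\alpha}$. If $e^{\xi_{k}}$ is irrational and $k$ is fixed, then $H(q_{k})\to\infty$ as $T\to\infty$ through values for which $k$ is exceptional. Dominated convergence gives $\Upsilon=o(1)$. Summing (\ref{dyad}) over dyadic intervals and using (\ref{HB}) proves the first assertion.

Now let $\alpha$ be algebraic. Then
$$\xi_{k}-\log q_{k}=-2ik\alpha^{-1}\log(-1)-\log q_{k},$$
and this is non-zero by the Gelfond--Schneider theorem. Baker \cite[Theorem 1]{Bak} shows the following for a non-zero linear form in $\log(-1)$ and $\log q$, whose coefficients are algebraic of bounded degree and of height at most $B_{0}\ge4$. Its modulus exceeds $(B_{0}\log H_{0})^{-C\log H_{0}}$, where $H_{0}=\max(4,H(q))$ and $C$ depends only on the degree. Here $B_{0}$ and $\log H_{0}$ are at most fixed powers of $\log T$. Every exceptional $k$ therefore has $\log H(q_{k})\gg\log T/\log\log T$. Combining this with $H(q_{k})\gg e^{2\pi\lvert k\rvert/\alpha}$ gives $\Upsilon\ll T^{-c'/\log\log T}$ for some $c'>0$. The second assertion now follows from (\ref{dyad}) and (\ref{HB}).\qed

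\begin{thebibliography}{99}
\bibitem{Bak} A. Baker, \emph{The theory of linear forms in logarithms}, in: Transcendence theory: advances and applications, Academic Press, 1977, 1--27.
\bibitem{BCH} R. Balasubramanian, J. B. Conrey and D. R. Heath-Brown, \emph{Asymptotic mean square of the product of the Riemann zeta-function and a Dirichlet polynomial}, J. Reine Angew. Math. 357 (1985), 161--181.
\bibitem{BBLR} S. Bettin, H. M. Bui, X. Li and M. Radziwi\l\l, \emph{A quadratic divisor problem and moments of the Riemann zeta-function}, J. Eur. Math. Soc. 22 (2020), 3953--3980.
\bibitem{BM} V. Blomer and Ph. Michel, \emph{The unipotent mixing conjecture}, J. Anal. Math. 151 (2023), 25--57.
\bibitem{Bur} C. Burrin, \emph{Equidistribution of continuous low-lying pairs of horocycles via Ratner's theorem}, arXiv:2408.03348.
\bibitem{DM} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993), 91--137.
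\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. (2) 161 (2005), 679--725.
\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{Toroidal families and averages of $L$-functions, I}, arXiv:2303.11664.
\bibitem{FKMS} \'E. Fouvry, E. Kowalski, Ph. Michel and W. Sawin, \emph{Toroidal families and averages of $L$-functions, II: cubic moments}, arXiv:2603.10746.
\bibitem{HB} D. R. Heath-Brown, \emph{The fourth power moment of the Riemann zeta function}, Proc. London Math. Soc. (3) 38 (1979), 385--422.
\bibitem{HY} C. P. Hughes and M. P. Young, \emph{The twisted fourth moment of the Riemann zeta function}, J. Reine Angew. Math. 641 (2010), 203--236.
\bibitem{Hux} M. N. Huxley, \emph{The rational points close to a curve}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 21 (1994), 357--375.
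\bibitem{Ing} A. E. Ingham, \emph{Mean-value theorems in the theory of the Riemann zeta-function}, Proc. London Math. Soc. (2) 27 (1926), 273--300.
\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. (2) 148 (1998), 339--360.
\bibitem{Kov} V. Kovaleva, \emph{Correlations of the squares of the Riemann zeta on the critical line}, arXiv:2401.13725.
\bibitem{LR} X. Li and M. Radziwi\l\l, \emph{The Riemann zeta function on vertical arithmetic progressions}, Int. Math. Res. Not. (2015), 325--354.
\bibitem{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, Ann. of Math. (2) 204 (2026); numbering as in arXiv:2211.11099.
\bibitem{LMW2} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Quantitative equidistribution and the local statistics of the spectrum of a flat torus}, arXiv:2305.18261.
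\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) 8 (1974), 73--82.
\bibitem{Naz} F. L. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. 5 (1994), 663--717.
\bibitem{Pl1} J. Pliego, \emph{Mixed moments of the Riemann zeta function}, arXiv:2210.15321.
\bibitem{Pl2} J. Pliego, \emph{Twisted mixed moments of the Riemann zeta function}, arXiv:2211.11450.
\bibitem{Sha} N. A. Shah, \emph{Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation}, Invent. Math. 177 (2009), 509--532.
\bibitem{Shi} Y. Shin, \emph{Equidistribution of expanding translates of smooth curves in homogeneous spaces under the action of a product of $\mathrm{SO}(n,1)$'s}, arXiv:2511.04799.
\bibitem{Sie} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. (2) 46 (1945), 340--347.
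\bibitem{Tit} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.
\end{thebibliography}

\end{document}
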